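# Convex variational integrals and continuity of vectorial minimizers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study local minimizers $u\colon\Omega\subset\mathbb R^n\to\mathbb R^N$ of $\int F(Du)$, where $F$ is convex and has $p$-growth, with no assumption of uniform convexity or smoothness. We show that $Du\in L^q_{\rm loc}$ for some $q>np/(n-1)$, so that $u$ is Hölder continuous if $p\ge n-1$. Both exponents are sharp, even for strictly convex $C^1$ integrands. For quadratic growth, all minimizers are therefore continuous precisely when $n\le3$, and minimizers in the plane need not be Lipschitz.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be open, where $n\ge2$, and let $1<p<\infty$. We consider convex integrands $F\colon\mathbb R^{N\times n}\to\mathbb R$ with
$$|\xi|^p\le F(\xi)\le L(1+|\xi|^p).\tag{1.1}$$
Matrices carry the Euclidean inner product $\xi:\zeta$ and its norm. A map $u\in W^{1,p}_{\rm loc}(\Omega,\mathbb R^N)$ is an *$F$-minimizer* if $\int_BF(Du)\le\int_BF(Du+D\varphi)$ for all balls $B\Subset\Omega$ and all $\varphi\in W^{1,p}_0(B,\mathbb R^N)$.

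By Giaquinta and Giusti [8], condition (1.1) alone gives $Du\in L^{p+\varepsilon}_{\rm loc}$, and hence continuity when $p\ge n$. We ask how much convexity adds to this.

**Problem 1.1.** For which $n$ and $p$ is every minimizer of every convex integrand satisfying (1.1) continuous? Which integrability of $Du$ is guaranteed independently of $L$ and $N$?

Polyconvexity guarantees no such gain when $p=n$. For $0<\gamma<1$ and large $K$, the map $|x|^{-\gamma}x$ minimizes the integrand $\max\{|\xi|^n,K\det\xi\}$, and its derivative is not in $L^{n/\gamma}_{\rm loc}$.

### 1.1. Results for strongly convex $F$

With quantitative convexity, the answer is classical. If $F$ is smooth and uniformly convex with bounded second derivatives, then minimizers are smooth for $n=2$ by Morrey [13]. Campanato [3] obtained Hölder continuity for $n\le p+2$ under the corresponding structure conditions with $p\ge2$. Šverák and Yan [16] found non-Lipschitz minimizers of smooth uniformly convex integrands for $n\ge3$, and unbounded ones for $n\ge5$.

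The upper bound on $D^2F$ can be dropped. Carozza, Kristensen and Passarelli di Napoli [4] showed that $|Du|^{(p-2)/2}Du\in W^{1,2}_{\rm loc}$ if $F\in C^1$ and $F-\ell|\xi|^p$ is convex for some $\ell>0$. Thus $Du\in L^{np/(n-2)}_{\rm loc}$ for $n\ge3$, and $Du$ is locally integrable to every power for $n=2$. See also De Filippis, Koch and Kristensen [5].

Degenerate convex integrands have been studied mainly in the scalar case, as surveyed in [11]. A singular planar minimizer of a polyconvex integrand was recently given by Guerra and Tione [9]. To our knowledge, Problem 1.1 has remained open, even for $p=2$ and $n=3,4$.

### 1.2. Results for general convex $F$

Our first result shows that convexity gains one dimension.

**Theorem 1.2.** *Suppose that $F$ is convex and satisfies (1.1), and that $p\ge n-1$. Then every $F$-minimizer has a locally Hölder continuous representative, with an exponent $\alpha(n,p,L)>1-(n-1)/p$.*

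This follows by the Morrey embedding from a higher integrability theorem, valid for all $p$. We write $h_B$ for the mean of $h$ over $B$.

**Theorem 1.3.** *Suppose that $F$ is convex and satisfies (1.1). There are $q>np/(n-1)$ and $C$, depending only on $n,p,L$, such that every $F$-minimizer satisfies, with $g=1+|Du|$,*
$$\big((g^q)_B\big)^{1/q}\le C\big((g^p)_{2B}\big)^{1/p}\qquad\text{whenever }2B\Subset\Omega .$$

### 1.3. Sharpness

The second dimension gained by strong convexity is lost in general.

**Theorem 1.4.** *Let $(n-2)/p<a<(n-1)/p$. There exist $N$, a strictly convex $F\in C^1(\mathbb R^{N\times n})$ with $|\xi|^p\le F(\xi)\le L|\xi|^p$ for some $L$, and an $F$-minimizer $u\in W^{1,p}_{\rm loc}(\mathbb R^n,\mathbb R^N)$ of class $C^1$ outside the origin, such that*
$$|u(x)|\approx|x|^{1-a},\qquad |Du(x)|\approx|x|^{-a}.$$

Here $Du\notin L^{n/a}_{\rm loc}$, and $n/a$ can be arbitrarily close to $np/(n-1)$. If $p<n-1$, we may take $a>1$, and then $u$ is unbounded. This solves Problem 1.1.

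**Corollary 1.5.** *Consider all $N$ and all convex $F$ satisfying (1.1) for some $L$. All minimizers are continuous if and only if $p\ge n-1$. All minimizers belong to $W^{1,q}_{\rm loc}$ if and only if $q\le np/(n-1)$.*

The numbers $N$ and $L$ in Theorem 1.4 depend on $a$. We do not determine the threshold for a fixed small $N$, or for $C^2$ integrands with positive definite Hessian.

As in [16], our examples use equivariant maps and quadratic null Lagrangians. From Mooney and Savin [12] we take the idea of letting some components compensate for the non-convexity of others, and then extending the integrand. The new step is to move the non-convexity away to infinity along infinite chains of oscillating waves. The waves share finitely many components through a coloring argument like that of Assouad [1].

## 2. Continuity based on higher integrability

In this section $u$ is an $F$-minimizer, $g=1+|Du|$, and constants depend only on $n,p,L$. We write $B_r=B(0,r)$ and assume that $B_3\Subset\Omega$.

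### 2.1. The stress field

There is $\Sigma\in L^{p'}(B_3,\mathbb R^{N\times n})$ with
$$\operatorname{div}\Sigma=0,\qquad \Sigma(x)\in\partial F(Du(x))\quad\text{a.e.}$$
Indeed, the directional derivative of $\zeta\mapsto\int_{B_3}F(\zeta)$ at $Du$ is sublinear and continuous on $L^p$, and nonnegative on gradients of $W_0^{1,p}$-maps. The Hahn–Banach theorem gives $\Sigma\in L^{p'}$ which annihilates these gradients and satisfies $\int F(Du+\zeta)\ge\int F(Du)+\int\Sigma:\zeta$ for all $\zeta\in L^p$. Taking $\zeta$ to be a constant matrix on a small ball and zero elsewhere gives the pointwise inclusion.

Convexity and (1.1) imply $|\Sigma|\le Cg^{p-1}$ and $\Sigma:Du\ge|Du|^p-L$. Set
$$e(x,y)=(\Sigma(x)-\Sigma(y)):(Du(x)-Du(y))\ge0 .$$
Although $e$ need not control $|Du(x)-Du(y)|$, it detects large ratios. If $g(x)\ge Mg(y)$, then $g(x)\ge M$ and
$$e(x,y)\ge(g(x)-1)^p-L-C(M^{-1}+M^{1-p}+M^{-p})g(x)^p .$$
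We may therefore fix $M$ so that
$$e(x,y)\ge\tfrac12g(x)^p\qquad\text{whenever }g(x)\ge Mg(y).\tag{2.1}$$

Difference quotient estimates of fractional order appear in [4]. The following one is summable over scales, which is needed at the endpoint $p=n-1$.

**Lemma 2.1.** *The function $I(x)=\int_{|h|<1}e(x,x+h)|h|^{-n-1}\,dh$ satisfies $\int_{B_1}I\le C\int_{B_3}g^p$.*

*Proof.* Take $0\le\eta\in C_0^\infty(B_{3/2})$ with $\eta=1$ on $B_1$, and write $\delta_hv=v(\cdot+h)-v$. For $|h|<1$, test $\operatorname{div}\delta_h\Sigma=0$ with $\eta\,\delta_hu$ and move the difference off $\Sigma$. This gives
$$\int\eta(x)\, e(x,x+h)\,dx=\int\Sigma:(\delta_{-h}u\otimes\delta_{-h}\nabla\eta)+\int\Sigma:\big((\delta_hu+\delta_{-h}u)\otimes\nabla\eta\big).$$
We integrate against $|h|^{-n-1}$ over $\varepsilon<|h|<1$. The first term on the right is at most $C|h|^2\int_{B_3}g^p$, so its contribution is admissible. For the second term, we use
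$$\int_{\varepsilon<|h|<1}\frac{\delta_{\pm h}u(x)}{|h|^{n+1}}\,dh=\int_0^1\int_{\varepsilon t<|z|<t}\frac{Du(x+z)\,z}{|z|^{n+1}}\,dz\,dt .$$
Truncated Riesz transforms are bounded on $L^p(\mathbb R^n)$, uniformly in the truncation [15, Ch. II]. By the Marcinkiewicz–Zygmund theorem, the bound for $\mathbb R^N$-valued functions is independent of $N$. Hence the last expression has norm at most $C\|Du\|_{L^p(B_3)}$ in $L^p(B_{3/2})$. Apply Hölder's inequality and let $\varepsilon\to0$. ∎

### 2.2. A reverse Hölder inequality

The next proof adapts the approach of Savin and Valdinoci [14] to the fractional Sobolev inequality. We localize it with a distance weight, as in [10].

**Lemma 2.2.** *For $s=np/(n-1)$, we have $\|g\|_{L^s(B_{1/2})}\le C\|g\|_{L^p(B_3)}$.*

*Proof.* Let $A=\|g\|_{L^p(B_3)}$ and $d(x)=1-|x|$. For $t_0>0$, define $G=\min\{d^{n/p}g,t_0\}$ on $B_1$. Consider a point $x$ with $t=G(x)>C'A$, and set
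$$Y=\{y\in B(x,d(x)/2):g(y)>g(x)/M\}.$$
Chebyshev's inequality gives $|Y|\le(MA/g(x))^p\le(M/C')^pd(x)^n$. We fix $C'$ so large that $2|Y|\le|B(x,d(x)/2)|$. Since $G\ge ct$ on $Y$, we also have $|Y|\le Ct^{-s}\|G\|_s^s$. Consequently, the radius
$$r=\min\{d(x)/2,\ C(\|G\|_s/t)^{s/n}\}$$
satisfies $|B(x,r)|\ge2|Y|$. Applying (2.1) on $B(x,r)\setminus Y$, and using $p+s/n=s$, we obtain
$$I(x)\ge c\,g(x)^p/r\ge c\,G(x)^s\|G\|_s^{-s/n}.$$
Lemma 2.1 now yields $\|G\|_s^s\le CA^s+CA^p\|G\|_s^{s/n}$. As $G$ is bounded, Young's inequality gives $\|G\|_s\le CA$. Let $t_0\to\infty$. ∎

*Proof of Theorems 1.3 and 1.2.* The maps $u(x_0+rx)/r$ are also $F$-minimizers. Thus Lemma 2.2 and a covering argument give $((g^s)_B)^{1/s}\le C((g^p)_{2B})^{1/p}$ whenever $2B\Subset\Omega$. By the local Gehring lemma [7, 10], such an inequality with $s>p$ remains true with $s$ replaced by some $q>s$. The new exponent and constant depend only on $n,p,s$ and $C$. This proves Theorem 1.3. If $p\ge n-1$, then $q>n$, and Theorem 1.2 follows with $\alpha=1-n/q$. ∎

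## 3. Counterexamples based on homogeneous maps

For the rest of the paper, fix $a$ as in Theorem 1.4 and set
$$b=(p-1)a,\qquad \beta=n-ap\in(1,2).$$
For $x,y\ne0$ we write $\hat x=x/|x|$, $\rho=|x-y|/|x|$, and
$$E(x,y)=\frac{|x-y|^2}{(|x|+|y|)^2}\big(|x|^{-ap}+|y|^{-ap}\big).$$
The function $E$ is symmetric, and
$$E(x,y)\approx\min\{1,\rho^2\}\big(|x|^{-ap}+|y|^{-ap}\big)\gtrsim\min\{1,\rho^2\}\,|x|^{-b}|y|^{-a}.\tag{3.1}$$

### 3.1. Preliminaries: triples and convex extension

A *triple* $(u,\Sigma,f)$ on an open set consists of a $C^1$ map $u$ into some $\mathbb R^N$, a continuous divergence-free field $\Sigma$ with values in $\mathbb R^{N\times n}$, and a continuous function $f$. Its *separation* is
$$S(x,y)=f(y)-f(x)-\Sigma(x):(Du(y)-Du(x)).$$
We use three operations on triples.

- A direct sum places the maps $u$, and the fields $\Sigma$, in separate components, and adds the functions $f$. The separations add.
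- Multiplying $\Sigma$ and $f$ by a real number multiplies $S$ by that number.
- For an invertible matrix $A$, the triple $(u\circ A^{-1},(\Sigma\circ A^{-1})A^{\mathsf T},f\circ A^{-1})$ has separation $S(A^{-1}x,A^{-1}y)$.

A triple on $\mathbb R^n\setminus\{0\}$ is *self-similar* with ratio $\tau>1$ if replacing $x$ by $\tau x$ multiplies $u,\Sigma,f$ by $\tau^{1-a},\tau^{-b},\tau^{-ap}$, respectively. Then $|u|\lesssim|x|^{1-a}$, $|Du|\lesssim|x|^{-a}$, $|\Sigma|\lesssim|x|^{-b}$ and $|f|\lesssim|x|^{-ap}$.

The next lemma is a convex extension result in the spirit of [2, 12]. Its Baire category step follows an idea from renorming theory [6].

**Lemma 3.1.** *If a self-similar triple satisfies $S\ge cE$ with $c>0$, then there is a strictly convex $F\in C^1$ with $F(\zeta)\approx|\zeta|^p$ and $F'(Du)=\Sigma$.*

*Proof.* Write $\xi=Du$. We use only the continuity and scaling of $\xi,\Sigma,f$, and the inequality $S\ge cE$. Letting $y\to\infty$ in this inequality gives
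$$\Sigma(x):\xi(x)-f(x)\ge c|x|^{-ap}.\tag{3.2}$$

For $t>0$, let $h(t)$ be the infimum of $|x|^{ap}S(x,y)$ over the pairs with $|x|^a|\xi(y)-\xi(x)|\ge t$. By self-similarity and uniform continuity on annuli, $\rho$ is bounded below on these pairs. Hence they satisfy $|x|^{ap}S\ge c(t)(1+(|x|/|y|)^{ap})$ with $c(t)>0$. Since also $|x|^a|\xi(y)-\xi(x)|\lesssim1+(|x|/|y|)^a$, the nondecreasing function
$$\chi(t)=\min\Big\{\varepsilon,\ \inf_{s\ge t}h(s)s^{-p}\Big\}$$
is positive for every $\varepsilon>0$. Put $\omega(t)=\int_0^t\chi(s)s^{p-1}ds$. Then $\omega$ is increasing and strictly convex, $\omega(t)\le\min\{h(t),\varepsilon t^p\}$, and $\omega(t)/t^p\to c_0>0$ as $t\to\infty$.

Define the strictly convex functions
$$F_x(\zeta)=f(x)+\Sigma(x):(\zeta-\xi(x))+|x|^{-ap}\omega(|x|^a|\zeta-\xi(x)|).$$
The bound $\omega\le h$ gives $F_x(\xi(y))\le f(y)$. For small $\varepsilon$, (3.2) and Young's inequality give $F_x(\zeta)\le C|\zeta|^p-\frac c2|x|^{-ap}$. Moreover, $F_x(\zeta)\to F_\infty(\zeta):=c_0|\zeta|^p$ as $x\to\infty$. Thus at each $\zeta$, the supremum $F_0=\sup_xF_x$ is attained by some $F_x$ or by $F_\infty$. It follows that $F_0$ is strictly convex. It also satisfies, with suitable constants,
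$$c'|\zeta|^p\le F(\zeta)\le C'|\zeta|^p,\qquad F(\xi(x))=f(x),\qquad\Sigma(x)\in\partial F(\xi(x)).\tag{3.3}$$

The dual data $(\Sigma,\xi,\Sigma:\xi-f)$ have separation $S(y,x)$, and $bp'=ap$. The same construction with $(b,p')$ in place of $(a,p)$ therefore gives a function satisfying (3.3) whose Legendre transform is strictly convex.

Fix $c',C'$ to suit both functions, and let $\mathcal X$ be the set of all convex functions satisfying (3.3). It is convex, and compact under locally uniform convergence. The Legendre transform maps it homeomorphically onto the analogous set for the dual data. In either set the strictly convex functions form a $G_\delta$ subset, which is dense because we may take convex combinations with one such function. By Baire's theorem, some $F\in\mathcal X$ has both $F$ and $F^*$ strictly convex. The latter property means that $F\in C^1$. ∎

### 3.2. A triple with a small defect

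Fix $m\in(1/2,\beta/2)$, which is possible since $\beta>1$.

**Lemma 3.2.** *There are $c_1,C_1>0$ with the following property. For every large integer $J$ there is a triple, self-similar with every ratio and having $|x|^{1-a}\hat x$ among the components of $u$, such that*
$$S(x,y)\ge c_1E(x,y)-C_1J^{-m}\min\{1,J\rho^2\}\,|x|^{-ap}\,\mathbf 1_{\{\rho\le1/2\}}.$$

*Proof.* For $j\ge0$ let $\Psi_j(\hat x)=\hat x^{\otimes(j+1)}$, and put $\kappa=n-1-b$. Using the gradient and Laplacian of the unit sphere, define
$$u_j=|x|^{1-a}\Psi_j,\qquad \Sigma_j=\frac{|x|^{-b}}{j+1}\big(\kappa\nabla_{\mathbb S}\Psi_j-\Delta_{\mathbb S}\Psi_j\otimes\hat x\big).$$
Then $\operatorname{div}\Sigma_j=0$. With $t=\hat x\cdot\hat y$ and $w=t^j$, we have
$$\Sigma_j(x)^{\mathsf T}u_j(y)=|x|^{-b}|y|^{1-a}\big[\kappa w\,\hat y+(btw-(1-t^2)w')\,\hat x\big].$$
Taking the divergence in $y$ gives $\Sigma_j(x):Du_j(y)=|x|^{-b}|y|^{-a}\mathcal Lw(t)$, where
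$$\mathcal Lw=-(1-t^2)^2w''+(a+b+1)\,t(1-t^2)w'+\big[(n-1)\beta+ab(1-t^2)\big]w.$$

We have $\mathcal L(1-t)^m=(1-t)^mq(t)$ with
$$q(t)=m(1-m)(1+t)^2-m(a+b+1)t(1+t)+(n-1)\beta+ab(1-t^2).$$
This quadratic is concave, as its leading coefficient is $-(m+a)(m+b)$. Also, $q(-1)=(n-1)\beta>0$ and $q(1)=(\beta-2m)(n-1+2m)>0$. Therefore $\mathcal L(1-t)^m\gtrsim1-t$ on $[-1,1]$.

Next we truncate the binomial series
$$(1-t)^m=\sum_{j\ge1}c_j(1-t^j),\qquad 0<c_j\lesssim j^{-1-m}.$$
Let $w_J$ be its $J$th partial sum. The bound $|t|^j\le e^{-j(1-t^2)/2}$ gives $|\mathcal L(1-t^j)|\lesssim\min\{1,j(1-t)\}$. Summing over $j>J$ and over $j\le J$, respectively, we get
$$\mathcal Lw_J\ge c(1-t)-CJ^{-m},\qquad|\mathcal Lw_J|\le CJ^{1-m}(1-t).$$
Together these imply $\mathcal Lw_J\ge c(1-t)-CJ^{-m}\min\{1,J(1-t)\}$.

For a large constant $M'$, independent of $J$, write
$$w=\frac{1-M'w_J}{(n-1)\beta}=\sum_{j=0}^J\gamma_jt^j.$$
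Then $k=\mathcal Lw$ satisfies $k(1)=1$ and
$$1-k(t)\ge(1-t)-CJ^{-m}\min\{1,J(1-t)\}.\tag{3.4}$$

Take $u=(u_j)_{j\le J}$, $\Sigma=(\gamma_j\Sigma_j)_{j\le J}$ and $f=|x|^{-ap}/p$. The separation is
$$S=\Big[\frac{|x|^{-ap}}{p'}+\frac{|y|^{-ap}}p-|x|^{-b}|y|^{-a}\Big]+|x|^{-b}|y|^{-a}(1-k(t)).$$
The bracket is the deficit in Young's inequality, and it is at least
$$c\,\Big(\frac{|x|-|y|}{|x|+|y|}\Big)^2\big(|x|^{-ap}+|y|^{-ap}\big).$$
Since $|x-y|^2=(|x|-|y|)^2+2|x||y|(1-t)$, the bracket plus $|x|^{-b}|y|^{-a}(1-t)$ is at least $cE$.

It remains to consider the error in (3.4). If $\rho\le1/2$, then $|y|\approx|x|$ and $1-t\le2\rho^2$, which gives the stated defect. If $\rho>1/2$, the error contributes at most $CJ^{-m}E$ by (3.1), and is absorbed for large $J$. ∎

## 4. Counterexamples based on waves

We now remove the defect of Lemma 3.2, one scale at a time.

**Proposition 4.1.** *There are $\tau>1$ and $C_2>0$ such that for every $\lambda\in(0,1]$, some self-similar triple with ratio $\tau$ satisfies*
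$$S(x,y)\ge\lambda^{-1}\rho^2|x|^{-ap}\,\mathbf 1_{\{\rho\le\lambda\}}-C_2E(x,y).$$

Let $H=\{x_n>0\}$. A *transport sum* is a finite sum
$$\Theta(x,z)=\sum_\nu\partial_{v_\nu}\psi_\nu(x)\,(1-\cos(k_\nu\cdot z)),$$
where $\psi_\nu\in C_0^\infty(H)$, $k_\nu\in\mathbb Z^n\setminus\{0\}$, $v_\nu\in\mathbb R^n$ and $v_\nu\perp k_\nu$.

### 4.1. Single waves

**Lemma 4.2.** *Let $\Theta$ be a transport sum. For each $\lambda\in(0,1]$ there is a smooth triple on $\mathbb R^n$ with $|u|+|Du|+|\Sigma|+|f|\le C$ and*
$$\Big|S(x,y)-\lambda\,\Theta\Big(x,\frac{y-x}\lambda\Big)\Big|\le C\min\{1,|x-y|^2\}.$$
*The triple and all $\psi_\nu$ are supported in a compact set $Z\subset H$. The set $Z$, the constant $C$ and the number of components are independent of $\lambda$.*

*Proof.* If $\chi\in C_0^\infty(H)$ equals $1$ on the support of $\psi$, then $4\psi=(\psi+\chi)^2-(\psi-\chi)^2$. Using direct sums and sign changes, it suffices to treat one term with $\psi=\alpha^2$ and $\alpha\in C_0^\infty(H)$.

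Put $\ell=k/|k|^2$, identify $\mathbb R^2$ with $\mathbb C$, and consider the quadratic form
$$Q(Du)=\operatorname{Im}\big(\overline{\partial_vu}\,\partial_\ell u\big)=\partial_vu_1\,\partial_\ell u_2-\partial_vu_2\,\partial_\ell u_1.$$
It is a null Lagrangian, so $(u,Q'(Du),Q(Du))$ is a triple for every smooth $u$. Its separation is $Q(Du(y)-Du(x))$.

Take $u=\lambda\alpha e^{ik\cdot x/\lambda}$. Write $d=e^{ik\cdot y/\lambda}-e^{ik\cdot x/\lambda}$ and $\delta=\min\{1,|x-y|\}$. Since $v\perp k$,
$$\partial_vu(y)-\partial_vu(x)=\lambda\big(\partial_v\alpha(x)\,d+O(\delta)\big),$$
$$\partial_\ell u(y)-\partial_\ell u(x)=(i\alpha+\lambda\partial_\ell\alpha)(x)\,d+O(\delta).$$
As $\lambda|d|\lesssim\delta$, we obtain $S=\lambda(\alpha\,\partial_v\alpha)(x)|d|^2+O(\delta^2)$. Finally, $|d|^2=2(1-\cos(k\cdot(y-x)/\lambda))$. ∎

### 4.2. Spreading the defect

Each $\partial_v\psi$ has integral zero, so a transport sum which is positive in one place is negative in another. We make the negative part small by spreading it over a large region. Let
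$$P(z)=\operatorname{dist}(z,2\pi\mathbb Z^n)^2,\qquad Tx=x+x_ne_1 .$$

**Lemma 4.3.** *There exist $C_0>0$, a nonempty open set $U\Subset H\cap B_1$, and $0\le\phi\in C_0^\infty(H)$ with $\phi=1$ on $U$, such that for every large $\Lambda$ some transport sum satisfies*
$$\Theta(x,z)\ge\phi(x)P(z)-C_0\Lambda^{-n}\phi(\Lambda^{-1}T^{-1}x)\,P(T^{-1}z).\tag{4.1}$$

*Proof.* For $k\in\mathbb Z^n$ we have $1-\cos(k\cdot z)\le\frac12|k|^2P(z)$. Conversely, if $k_0\in\mathbb Z^n$ and $\mathcal K=\{k_0,k_0+e_1,\dots,k_0+e_n\}$, then
$$P(z)\lesssim\sum_{k\in\mathcal K}(1-\cos(k\cdot z)),$$
because $|e^{iz_l}-1|\le|e^{ik_0\cdot z}-1|+|e^{i(k_0+e_l)\cdot z}-1|$.

Let $W\subset\mathbb R^n$ be a proper subspace. Choose $k_0$ so that $\mathcal K$ avoids the line $\mathbb Re_n$ and, if $\dim W=n-1$, also the line $W^\perp$. For each $k\in\mathcal K$ we can then pick $v_k\in(k^\perp\cap H)\setminus W$, as short as we like.

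For $0\le\psi\in C_0^\infty(H)$ and $v\in H$, put
$$M_v\psi(x)=\frac1\Lambda\int_\Lambda^{2\Lambda}\psi(x-sv)\,ds,\qquad \psi_v(x)=\frac1\Lambda\int_\Lambda^{2\Lambda}\!\!\int_0^s\psi(x-s'v)\,ds'\,ds.$$
Both functions lie in $C_0^\infty(H)$, and $\partial_v\psi_v=\psi-M_v\psi$. Hence a fixed multiple of the transport sum $\sum_k\partial_{v_k}\psi_{v_k}(x)(1-\cos(k\cdot z))$ is at least
$$\Big(\psi(x)-C\sum_{k\in\mathcal K}M_{v_k}\psi(x)\Big)P(z),$$
with $C$ independent of $\psi$ and $\Lambda$.

Apply this to $\psi=\phi$, which is specified below, with $W=\{0\}$. Then apply it to each negative term, taking for $W$ the span of the directions already used in that term. After $n$ rounds, the sum of the resulting transport sums satisfies
$$\Theta(x,z)\ge\Big(\phi(x)-C\sum M_{v_n}\cdots M_{v_1}\phi(x)\Big)P(z).$$
The sum runs over finitely many bases $(v_1,\dots,v_n)$ of vectors in $H$, which do not depend on $\phi$ or $\Lambda$. By a linear change of variables,
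$$M_{v_n}\cdots M_{v_1}\phi\le\Lambda^{-n}\|\phi\|_{L^1}\,|\det(v_1,\dots,v_n)|^{-1}.$$
This function is supported in $\operatorname{spt}\phi+\Lambda\Pi$, where $\Pi=\{\sum s_lv_l:1\le s_l\le2\}$.

If the vectors are short enough, all the compact sets $T^{-1}\Pi$ lie in an open set $U\Subset H\cap B_1$. Choose $\phi$ with $\phi=1$ on $U$. For large $\Lambda$, we have $\phi(\Lambda^{-1}T^{-1}x)=1$ on every set $\operatorname{spt}\phi+\Lambda\Pi$. Lastly, $P(z)\le\|T\|^2P(T^{-1}z)$, since $T$ preserves $\mathbb Z^n$. This proves (4.1). ∎

Since $\beta>1$, we can fix $\Lambda>1$ so large that Lemma 4.3 applies and
$$\theta^2:=C_0\Lambda^{1-\beta}<1.$$
Iterating (4.1) gives the telescoping estimate
$$\sum_{j\ge0}(C_0\Lambda^{-n})^j\,\Theta(\Lambda^{-j}T^{-j}x,\,T^{-j}z)\ge\phi(x)P(z).\tag{4.2}$$
For each $x$, only finitely many terms are nonzero.

### 4.3. Chains of waves

*Proof of Proposition 4.1.* All constants below are independent of $\lambda$, $i$ and $j$.

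*Step 1: the pieces.* For $j\ge0$, let $(\tilde u_j,\tilde\Sigma_j,\tilde f_j)$ be given by Lemma 4.2 for our $\Theta$ and the parameter $\lambda\Lambda^{-j}$. For $i\in\mathbb Z$, put $r=\Lambda^{i+j}$ and $X=r^{-1}T^{-j}x$, and define
$$u_{ij}=\theta^jr^{1-a}\tilde u_j(X),\qquad\Sigma_{ij}=\theta^jr^{-b}\tilde\Sigma_j(X)(T^j)^{\mathsf T},\qquad f_{ij}=\theta^{2j}r^{-ap}\tilde f_j(X).$$
This is a triple supported in $Z_{ij}=rT^jZ$. For some $R_0\ge1$, every $x\in Z_{ij}$ satisfies
$$R_0^{-1}r\le x_n\le R_0r,\qquad|x_1/x_n-j|\le R_0,\qquad|x|\le(R_0+j)x_n.\tag{4.3}$$
Since $\|T^{\pm j}\|\le1+j$, there are numbers $\varepsilon_j=C(1+j)^C\theta^j$ such that
$$|x|^{a-1}|u_{ij}|+|x|^a|Du_{ij}|+|x|^b|\Sigma_{ij}|+|x|^{ap}|f_{ij}|\le\varepsilon_j.\tag{4.4}$$

We have $\theta^2\Lambda^{-ap-1}=C_0\Lambda^{-n}$. Thus the separation of this piece is
$$S_{ij}=\lambda\Lambda^{-iap}(C_0\Lambda^{-n})^j\,\Theta\Big(\Lambda^{-i-j}T^{-j}x,\ T^{-j}\frac{y-x}{\lambda\Lambda^i}\Big)+\mathcal R_{ij}.\tag{4.5}$$
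The remainder vanishes unless $x$ or $y$ lies in $Z_{ij}$. In that case,
$$|\mathcal R_{ij}|\lesssim\theta^{2j}r^{-ap}\min\Big\{1,\frac{(1+j)^2|x-y|^2}{r^2}\Big\}\lesssim E(x,y).\tag{4.6}$$
The last inequality follows from (3.1), (4.3), the symmetry of $E$, and the boundedness of $(1+j)^C\theta^{2j}$.

*Step 2: coloring.* Fix an integer $R>2R_0+1$ with $\Lambda^R>2R_0^2$. The *color* of $(i,j)$ is its residue class in $(\mathbb Z/R\mathbb Z)^2$. We claim that for distinct pairs of the same color,
$$x\in Z_{ij},\ y\in Z_{i'j'}\quad\Longrightarrow\quad\rho\ge c(1+j)^{-2}.\tag{4.7}$$
Suppose this fails with a sufficiently small $c$. Then (4.3) gives $1/2\le y_n/x_n\le2$ and $|y_1/y_n-x_1/x_n|\le1$. Hence $|j-j'|\le2R_0+1$, so $j=j'$. It follows that $\Lambda^{|i-i'|}\le2R_0^2$, so $i=i'$, a contradiction.

We add up the pieces of each color in the same components. Their supports are disjoint by (4.7). For fixed $j$ they are locally finite in $\mathbb R^n\setminus\{0\}$, and $\varepsilon_j\to0$. By (4.4), the sums of $u_{ij},Du_{ij},\Sigma_{ij},f_{ij}$ converge locally uniformly there and define a triple. We then take the direct sum over the $R^2$ colors. The result is self-similar with ratio $\tau=\Lambda^R$.

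*Step 3: the separation.* For given $x,y$, the separation of this triple equals $\sum S_{ij}(x,y)$ plus at most one cross term per color. A cross term has the form $-\Sigma_{ij}(x):Du_{i'j'}(y)$, with $x$ and $y$ as in (4.7). By (4.4), (4.7) and (3.1), its absolute value is at most
$$\varepsilon_j\varepsilon_{j'}|x|^{-b}|y|^{-a}\lesssim(1+j)^4\varepsilon_j\varepsilon_{j'}E\lesssim E.$$
At most $2R^2$ of the remainders in (4.6) are nonzero. Summing the main terms of (4.5) over $j$ by means of (4.2), we obtain
$$S(x,y)\ge\lambda\sum_{i\in\mathbb Z}\Lambda^{-iap}\phi(\Lambda^{-i}x)\,P\Big(\frac{y-x}{\lambda\Lambda^i}\Big)-CE(x,y).$$
Every term of this sum is nonnegative. If $x\in\Lambda^iU$ and $\rho\le\lambda$, then $|x|\approx\Lambda^i$ and $|y-x|\le\lambda\Lambda^i$. In that case the $i$th term, with its factor $\lambda$, is at least $c\lambda^{-1}\rho^2|x|^{-ap}$.

Finally, finitely many images of $\bigcup_i\Lambda^iU$ under linear similarities cover $\mathbb R^n\setminus\{0\}$. These maps preserve $\rho$ and multiply $E$ and $|x|^{-ap}$ by constants. The direct sum of the corresponding transformed triples, with $\Sigma$ and $f$ multiplied by a large constant, proves the proposition. ∎

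### 4.4. Choosing the parameters

*Proof of Theorem 1.4.* Let $J=4^l$ be large, and start with the triple of Lemma 3.2. For each $\lambda\in\{1,2^{-1},\dots,2^{-l}\}$, take the triple of Proposition 4.1 and multiply its $\Sigma$ and $f$ by $4C_1J^{-m}/\lambda$. Let $(u,\Sigma,f)$ be the direct sum of all these triples. It has finitely many components and is self-similar with ratio $\tau$.

If $\rho\le1/2$, the smallest $\lambda\ge\rho$ in our list satisfies $\lambda\le\max\{2\rho,J^{-1/2}\}$. Its positive contribution to the separation is
$$4C_1J^{-m}\rho^2\lambda^{-2}|x|^{-ap}\ge C_1J^{-m}\min\{1,J\rho^2\}\,|x|^{-ap},$$
which cancels the defect of Lemma 3.2. Since $\sum_\lambda\lambda^{-1}\le2J^{1/2}$, we conclude that
$$S\ge\big(c_1-8C_1C_2J^{1/2-m}\big)E.$$
As $m>1/2$, we can fix $J$ so that $S\ge c_1E/2$. Lemma 3.1 then gives a strictly convex $F\in C^1$ with $F(\xi)\approx|\xi|^p$ and $F'(Du)=\Sigma$.

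Self-similarity and the component $|x|^{1-a}\hat x$ give $|u|\approx|x|^{1-a}$ and $|Du|\approx|x|^{-a}$. We have $ap=bp'<n$ and $b<n-1$. Cutting off test functions near the origin therefore shows that $u\in W^{1,p}_{\rm loc}(\mathbb R^n,\mathbb R^N)$, and that $\Sigma\in L^{p'}_{\rm loc}$ is divergence-free in all of $\mathbb R^n$. By convexity,
$$\int_B\big(F(Du+D\varphi)-F(Du)\big)\ge\int_B\Sigma:D\varphi=0$$
for every ball $B$ and every $\varphi\in W_0^{1,p}(B,\mathbb R^N)$. Thus $u$ is an $F$-minimizer. Multiplying $F$ by a constant gives $|\xi|^p\le F(\xi)\le L|\xi|^p$. ∎
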